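\documentclass[english]{amsart}
\usepackage{babel,amsmath,amssymb}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\sA{{\mathcal A}}
\newcommand\sC{{\mathcal C}}
\newcommand\sE{{\mathcal E}}
\newcommand\sF{{\mathcal F}}
\newcommand\sG{{\mathcal G}}
\newcommand\sH{{\mathcal H}}
\newcommand\sN{{\mathcal N}}
\newcommand\sO{{\mathcal O}}
\newcommand\sQ{{\mathcal Q}}
\newcommand\bC{{\mathbb C}}
\newcommand\bP{{\mathbb P}}
\newcommand\bQ{{\mathbb Q}}
\newcommand\bR{{\mathbb R}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title{Nonvanishing for real divisors on Calabi-Yau varieties}
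\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Serrano [Se95] conjectured that $K_X+tL$ is ample for large $t$ if the line
bundle $L$ has positive degree on every curve of the projective manifold $X$.
On threefolds the essential step is to find a single effective divisor in the
face of the pseudo-effective cone determined by $K_X+tL$. Campana, Chen and
Peternell [CCP05] settled all threefolds except the Calabi-Yau threefolds with
$L\cdot c_2=0$. They also pointed out that the conjecture is really a statement
about the boundary of a cone.

Suppose then that $K_X\equiv 0$. The recent proof of generalised abundance
[OA26b] shows that nef line bundles on $X$ are numerically semi-ample. This
describes the rational points of the nef cone. But already on abelian surfaces
there are faces without any non-zero rational point, and for such faces
abundance gives no information: a rational approximation of a boundary class
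need not stay on the boundary. The Morrison-Kawamata cone conjecture
[Mo93, Ka97] is meant to control the whole cone, but it is open in general. So
one needs a form of nonvanishing which makes sense for real classes.

\begin{question}
Let $K_X\equiv 0$, and suppose that the boundary of the pseudo-effective cone
contains a segment whose {\rm direction} is rational. Is this always caused by
effective divisors?
\end{question}

No point of the segment is assumed to be rational, or nef. Our main result is
a positive answer in all dimensions.

\begin{theorem}\label{main}
Let $X$ be a $\bQ$-factorial projective klt variety with $K_X\equiv0$. Let $L$
be an $\bR$-divisor and $N$ a $\bQ$-divisor such that $L+N$ and $L-N$ are
pseudo-effective. Then
$$N\equiv\sum a_iD_i,\qquad a_i\in\bQ,$$
where the $D_i$ are prime divisors such that $L-\epsilon D_i$ is
pseudo-effective for some $\epsilon>0$.
\end{theorem}

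In other words, for {\it every} face of the pseudo-effective cone, the rational
classes in its linear span are generated by the prime divisors which the face
contains. Call a pseudo-effective class $L$ {\it totally irrational} if there
is no rational class $N\not\equiv0$ with $L\pm N$ pseudo-effective.

\begin{corollary}\label{cor}
Let $X$ be as in (\ref{main}) and $L$ a pseudo-effective $\bR$-divisor.
\begin{enumerate}
\item $L\equiv D+L_0$, with $D$ an effective $\bR$-divisor and $L_0$ totally
irrational.
\item There are a birational contraction $X\dashrightarrow X'$ and a fibration
$f:X'\to Y$ with the following property. The rational classes in the span of
the face of $L$ are exactly the rational combinations of the prime divisors
which are contracted or are vertical for $f$.
\item If $L$ is rational and has positive degree on every covering family of
curves, then $L$ is big. In particular, strictly nef line bundles on $X$ are
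ample.
\end{enumerate}
\end{corollary}

The last sentence contains the case left open in [CCP05]. It also follows from
[OA26b], which is not used here. We deduce (\ref{main}) from an estimate which
holds on the whole cone, with a constant independent of the variety. It applies
to the irreducible varieties of (\ref{irr}), for instance to Calabi-Yau
manifolds in the strict sense and to projective hyperk\"ahler manifolds.

\begin{theorem}\label{short}
There is a number $c=c(n,\rho)>0$ with the following property. Let $X$ be an
irreducible $K$-trivial variety of dimension $n$ and Picard number $\rho$. Let
$P$ be an $\bR$-divisor and $N\not\equiv0$ a Cartier divisor such that $P+N$
and $P-N$ are pseudo-effective. Then
\begin{enumerate}
\item $\vol(P)\geq c^n$, or
\item $P-cE$ is pseudo-effective for some Weil divisor $E\not\equiv0$ with
$\kappa(E)\geq0$.
\end{enumerate}
\end{theorem}

Our starting point is the projective bundle over $X\times X$ introduced in the
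proof of abundance [OA26a], together with the jet estimate for it given by Hu,
Ji and Liu [HJL26]. In those papers an induction on the dimension shows that
the proper subvarieties through a very general point are of general type, and
therefore not too small. For a real class no such induction is available. We
replace it by two arguments. In \S2 we show that small subvarieties are the
leaves of a foliation whose canonical class is small, and in \S3 we apply this
both to $X$ and to the bundle. The effective classes obtained in this way are
small only in comparison with the Seshadri constant, and they may be rigid. A
duality argument in \S4 removes the Seshadri constant from the estimate and
proves (\ref{short}). Theorem \ref{main} is proved in \S5 and the corollary
in \S6.

We do not prove the cone conjecture. Nor do we decide whether a real divisor
$L$ with $L\cdot C\geq1$ for all curves $C$ must be ample when $K_X\equiv 0$.
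Both problems require an understanding of the totally irrational classes.

\tableofcontents

\section{Definitions and known results}

All varieties are complex and projective. On a normal $\bQ$-factorial variety
$X$ we write $D\leq D'$ if $D'-D$ is pseudo-effective. For $L\geq0$ put
$$F(L)=\{D\mid 0\leq D\leq aL\text{ for some }a>0\}\subset N^1(X)_{\bR}.$$
This is the smallest face of the pseudo-effective cone containing $L$. Its
linear span $V(L)$ consists of the $D$ with $-aL\leq D\leq aL$ for some $a$. A
pseudo-effective class in $V(L)$ lies in $F(L)$. A class in $N_1(X)_{\bR}$ is
{\it movable} if it is non-negative on all effective divisors. Weil divisors
have integral coefficients.

\begin{definition}\label{irr}
An irreducible $K$-trivial variety is a $\bQ$-factorial variety $X$ of
dimension $n\geq2$ with canonical singularities such that
\begin{enumerate}
\item $K_X\sim0$ and $H^1(X,\sO_X)=0$;
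\item $c_1(\sF)\not\equiv0$ for every subsheaf $\sF\subset T_X$ with
$0<{\rm rk}\,\sF<n$.
\end{enumerate}
\end{definition}

By the singular Beauville-Bogomolov decomposition [HP19, GGK19], a klt variety
with $K\equiv0$ has a finite cover which is the product of an abelian variety
and of canonical varieties satisfying (1) and having stable tangent sheaf. A
small $\bQ$-factorialization of such a factor is irreducible in the above
sense.

\begin{definition}\label{lambda}
Let $\sE\subset N^1(X)_{\bR}$ be the set of non-zero classes of Weil divisors
$E$ with $\kappa(E)\geq0$. For $P\geq0$ set
$$\lambda(P)=\sup\Big\{\sum t_i\ \Big|\ \sum t_iE_i\leq P,\ E_i\in\sE,\
t_i\geq0\Big\}.$$
\end{definition}

Fix a very ample divisor $A$ and put $\deg D=D\cdot A^{n-1}$. The set $\sE$
lies in a lattice and $\deg\geq1$ on $\sE$, so $\lambda(P)\leq\deg P$. The
function $\lambda$ is monotone, homogeneous and concave. Hence it is continuous
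on the big cone, where it is positive.

We need the following known results. Parts (1) and (2) are from [CP19] and
[GKP16]. Part (3) is [Bi23, 1.4], applied to a minimal model of $H$ given by
[BCHM10]. Part (4) is from [Na04, V.1].

\begin{theorem}\label{known}\
\begin{enumerate}
\item Let $B$ be a reduced simple normal crossing divisor on a manifold $Y$,
with $K_Y+B\geq0$. Then every quotient of $\Omega^1_Y(\log B)$ has
pseudo-effective first Chern class.
\item On a normal $\bQ$-factorial variety, torsion free sheaves have
Harder-Narasimhan filtrations with respect to any movable class, and
$\mu_{\max}$ is additive in reflexive tensor products.
\item There is an integer $m_n$ such that $|m_nH|$ is birational for every big
Weil divisor $H$ on a $\bQ$-factorial klt $n$-fold with $K\equiv0$.
\item A manifold $Y$ carries an ample divisor $A$ such that $H^0(G+A)\neq0$
for every Cartier divisor $G\geq0$. If an $\bR$-divisor $Q\geq0$ is not
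numerically equivalent to an effective $\bR$-divisor, then
$h^0(\lfloor tQ\rfloor+A')$ is unbounded as $t\to\infty$, for some ample $A'$.
\end{enumerate}
\end{theorem}

Two further results are taken from recent preprints. The first is the existence
of good minimal models for klt pairs with pseudo-effective log canonical
divisor ([OA26a], see also [HJL26, 1.1]). The second is [HJL26, 4.3], which we
now state. A subscript $i=1,2$ denotes pull-back from the $i$-th factor of a
product.

\begin{theorem}[Hu-Ji-Liu]\label{jets}
Let $W$ be a manifold of dimension $n\geq2$, $G$ a $\bQ$-divisor, $N$ a Cartier
divisor and $r$ a positive integer. Let
$\pi:\bP(\sO(N_1)\oplus\sO(N_2))\to W\times W$ have tautological class $\xi$,
and put $M=\pi^*(G_1+G_2)+r\xi$. Suppose that $mG$ is Cartier and that $|mM|$
generates $l$-jets at a general point, $l>0$. Put $a=l/((n+2)m)$. Then for
every $x\in W$ there is an effective $\bQ$-divisor
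$$D_x\sim_{\bQ}2G+rN+aK_W\quad\text{with}\quad\mult_xD_x\geq a.$$
\end{theorem}

All our effective divisors come from the following standard consequence of a
theorem of Kawamata.

\begin{lemma}\label{eff}
Let $X$ be normal and not uniruled, and let $\sG\subset T_X$ be a saturated
foliation with algebraic leaves. Then some positive multiple of
$K_{\sG}=-c_1(\sG)$ is linearly equivalent to an effective divisor.
\end{lemma}

\begin{proof}
Let $U\to Y$ be the normalized family of leaves, with $Y$ smooth. It is
equidimensional and $U\to X$ is birational. Choose a finite cover $Y'\to Y$,
with $Y'$ smooth, such that the normalization $U'$ of $U\times_YY'$ has reduced
fibers in codimension one. Then $K_{U'/Y'}$ is the pull-back of the canonical
divisor of the induced foliation on $U$. The general fiber is not uniruled, so
it has a good minimal model. By [Ka85, 1.1] we have $\kappa(K_{U''/Y'})\geq0$
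for a resolution $U''$ of $U'$. Now push forward to $X$.
\end{proof}

\section{Successive minima and foliations}

In this section $Z$ is a normal $\bQ$-factorial variety of dimension $d$ and
$M$ is a big $\bQ$-divisor. Let $|M|_{\bQ}$ be the set of effective
$\bQ$-divisors $\bQ$-linearly equivalent to $M$. A point is very general if it
is generic over a countable algebraically closed field of definition of the
data. The following notion is due to Ambro and Ito [AI20]; we reverse their
ordering.

\begin{definition}
For $z\in Z$ very general and $t\geq0$, let $B_z(t)$ be the intersection of the
supports of all $D\in|M|_{\bQ}$ with $\mult_zD>t$. For $1\leq i\leq d$ put
$$s_i=s_i(M)=\inf\{t\mid\dim_zB_z(t)\geq i\}.$$
\end{definition}

Thus $0<s_1\leq\dots\leq s_d=\sup_D\mult_zD$. The $s_i$ are homogeneous, and
they do not decrease when an effective divisor is added to $M$. Hence they are
monotone for $\leq$, and they extend to continuous functions on the big cone.
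We recall two facts from [AI20].

\begin{lemma}\label{AI}\
\begin{enumerate}
\item $s_1\cdots s_d\leq\vol(M)\leq s_d^{\,d}$.
\item $s_1$ is the Seshadri constant, i.e.\ the supremum of the ratios $l/m$
such that $|mM|$ generates $l$-jets at a general point.
\end{enumerate}
\end{lemma}

A non-zero section $\sigma$ of $mM$ has an initial form ${\rm in}_z\sigma$,
which is a homogeneous polynomial on $T_zZ$. The {\it degree along} $v\in T_zZ$
of a polynomial $p$ is the degree of $p(x+uv)$ in $u$. Let $\delta(v)$ be the
supremum, over all $m$ and $\sigma$, of $1/m$ times the degree of
${\rm in}_z\sigma$ along $v$. The next lemma is a version of the
differentiation lemma of [EKL95]; compare [HJL26, 5.3].

\begin{lemma}\label{diff}
Let $t>s_i$. There is a closed set $\Gamma_z$ with
$z\in\Gamma_z\subset B_z(t)$ and $\dim_z\Gamma_z\geq i$, such that
$$\mult_yD\geq\mult_zD-t\qquad\text{for all }y\in\Gamma_z\cap Z_{\rm reg},\
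D\in|M|_{\bQ}.$$
Moreover $\delta(v)\leq t$ for every $v$ in the tangent cone of $\Gamma_z$
at $z$.
\end{lemma}

\begin{proof}
The sets $B_z(t)$ are the very general fibers of a closed subset of
$Z\times Z$. Choose an irreducible component $\Gamma$ through $(z,z)$ whose
fiber $\Gamma_z$ has dimension at least $i$ at $z$. As $z$ is very general,
$\Gamma$ contains the diagonal. So both projections $p_1,p_2:\Gamma\to Z$ are
dominant.

Fix $m$ and put $l=\lfloor tm\rfloor$. At the generic point $(z,y)$ of
$\Gamma$, a section of $mM$ with vanishing $l$-jet at $z$ vanishes at $y$.
Hence, locally on a dense open subset of $\Gamma$, there are regular functions
$h_\alpha$ with
$$p_2^*\sigma=\sum_{|\alpha|\leq l}h_\alpha\,p_1^*(\partial^\alpha\sigma)
\qquad\text{for all }\sigma\in H^0(mM).$$
We may assume that $p_2$ is smooth on this open set. There we get
$\ord_y\sigma\geq\ord_z\sigma-l$. The open set meets every component of
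$\Gamma_z$, so the first claim follows by semicontinuity.

Let $j=\ord_z\sigma$. The derivatives of $\sigma$ of order less than $j-l$
vanish on $\Gamma_z$. So the same derivatives of ${\rm in}_z\sigma$ vanish at
$v$. This says that ${\rm in}_z\sigma$ has degree at most $l$ along $v$.
\end{proof}

That a gap between Seshadri constant and volume produces a fibration is an idea
of Nakamaye [Na03] and Hwang-Keum [HK03]. What we need in addition is the bound
(2) below. Put $C_d=2^{d+4}(d+1)!$.

\begin{proposition}\label{gap}
Let $\Omega\supset\Omega_Z^{[1]}$ be a reflexive sheaf of rank $d$ such that
$c_1(\mathcal S)\leq0$ for every subsheaf $\mathcal S\subset\Omega$. Suppose
that $s_{k+1}\geq C_ds_k$ for some $0<k<d$.
\begin{enumerate}
\item $B_z(2s_k)$ is smooth of dimension $k$ at $z$. Its components $V_z$
through $z$ are the very general fibers of a rational map, and
$\mult_{V_z}D\geq\mult_zD-2s_k$ for all $D\in|M|_{\bQ}$.
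\item Let $\sN\subset\Omega$ be the saturated conormal sheaf of these fibers.
Then
$$-\frac{s_{k+1}}{C_d}\,c_1(\sN)\leq M.$$
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Put $t=2s_k$, so that $s_k<t<2t<s_{k+1}$. Let $V$ be a component through
$z$ of the set $\Gamma_z$ of (\ref{diff}), of dimension at least $k$. Since
$\dim_zB_z(2t)=k$, it has dimension $k$ and is a component of $B_z(2t)$. A very
general point $y$ of $V$ is very general in $Z$, because $z\in V$. If
$\mult_zD>2t$, then $\mult_yD>t$. Hence
$$B_y(t)\subset B_z(2t).$$
Near $y$ the right hand side is the manifold $V$, and the left hand side has
dimension $k$. So $B_y(t)=V$ near $y$. Thus for every very general point $y$ of
$Z$ the set $B_y(t)$ is smooth at $y$, and $V_y=V_z$ for very general
$y\in V_z$. The required map is $z\mapsto[V_z]$. Let $\sF$ be the foliation by
its fibers. By (\ref{diff}) we have the multiplicity bound, and also
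$\delta\leq t$ on $\sF_z$.

\vskip .2cm\noindent
(2) Fix a movable class $\gamma$ and take slopes with respect to it. Let
$\sQ=\sN/\sN'$ be the last quotient of the Harder-Narasimhan filtration of
$\sN$, and write its slope as $-\nu$. Then $\nu\geq0$ and
$$-c_1(\sN)\cdot\gamma\leq d\nu.\eqno(*)$$
Put $\sC=\Omega/\sN$. All subsheaves of $\Omega$ have non-positive degree, so
$$\mu_{\max}(\sN')\leq0,\qquad\mu_{\max}(\sQ)=-\nu,\qquad
\mu_{\max}(\sC)\leq d\nu.$$

Let $m$ be large and divisible. We work outside a set of codimension two.
Filter the trivial bundle $H^0(mM)\otimes\sO_Z$ by the kernels of the maps to
the jet bundles. The $j$-th graded piece is the sheaf of initial forms of
degree $j$, a subsheaf of $S^j\Omega\otimes\sO(mM)$. Next filter $S^j\Omega$ so
that its graded pieces are
$$S^a\sN'\otimes S^b\sQ\otimes S^c\sC,\qquad a+b+c=j,$$
ordered by increasing $b+c$, and then by increasing $c$. We obtain a filtration
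of the trivial bundle whose graded pieces are subsheaves of these sheaves
twisted by $mM$. Let $r_{abc}$ be their ranks. The degrees add up to zero, so
(\ref{known}.2) gives
$$0\leq\sum r_{abc}\,\big(mM\cdot\gamma-(b+c)\nu+(d+1)c\nu\big).\eqno(**)$$
If $r_{abc}\neq0$ then $c\leq tm$, since $\delta\leq t$ on $\sF_z$.

We claim that $b+c$ is large on average. Take $z$ very general also with
respect to $\sN'$. Let $\sF'_z\subset T_zZ$ be the annihilator of $\sN'$; it
strictly contains $\sF_z$. By (\ref{diff}), the vectors $v$ tangent to
$B_z(2s_i)$ with $\delta(v)\leq2s_i$ span a space of dimension at least $i$. So
we can successively choose a basis $v_1,\dots,v_d$ of $T_zZ$ with
$$v_1,\dots,v_k\in\sF_z,\qquad v_{k+1}\in\sF'_z,\qquad
\delta(v_i)\leq2s_i\ \text{ for }i\neq k+1.$$
Put $u=s_{k+1}/(2^{d+1}d!)$. The sum of the $r_{abc}$ with $b+c\leq um$ is the
dimension of the space of initial forms having degree at most $um$ along every
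vector of $\sF'_z$. Counting monomials in the coordinates given by the $v_i$,
we see that this dimension is at most
$$(um+1)\prod_{i\neq k+1}(2s_im+1)=\frac{s_1\cdots s_d}{4\,d!}\,m^d+O(m^{d-1}).$$
By (\ref{AI}.1) this is less than $\frac12h^0(mM)$. Hence the average of $b+c$,
with weights $r_{abc}$, is at least $um/2$.

By assumption $(d+1)t\leq u/4$. Therefore $(**)$ and $(*)$ yield
$$M\cdot\gamma\geq\Big(\frac u2-(d+1)t\Big)\nu\geq\frac u4\,\nu\geq
\frac{s_{k+1}}{C_d}\,d\nu\geq-\frac{s_{k+1}}{C_d}\,c_1(\sN)\cdot\gamma.$$
This holds for all movable $\gamma$, and (2) follows by duality.
\end{proof}

\begin{corollary}\label{width}
Let $X$ be an irreducible $K$-trivial variety of dimension $n$ and $P$ a big
$\bR$-divisor. Then
$$s_n(P)\leq C_n^{\,n}\max\{s_1(P),\lambda(P)\}.$$
\end{corollary}

\begin{proof}
By continuity we may take $P$ rational. Applying (\ref{known}.1) on a
resolution and pushing forward, we see that $\Omega^{[1]}_X$ satisfies the
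hypothesis of (\ref{gap}). Suppose $s_{k+1}\geq C_ns_k$, and let $\sF$ be the
resulting foliation. Then $-c_1(\sN)=K_{\sF}$, and this class lies in $\sE$ by
(\ref{eff}) and (\ref{irr}.2). So $s_{k+1}\leq C_n\lambda(P)$. Thus
$s_{k+1}\leq C_n\max\{s_k,\lambda(P)\}$ for every $k$.
\end{proof}

\section{A projective bundle over $X\times X$}

We now show that an integral class which is very short on the scale of the
Seshadri constant forces the existence of short effective classes.

\begin{proposition}\label{core}
For all $n\geq2$ and $\Lambda\geq1$ there is a positive integer
$q=q(n,\Lambda)$ with the following property. Let $X$ be an irreducible
$K$-trivial variety of dimension $n$, $P$ a big $\bR$-divisor and
$N\not\equiv0$ a Cartier divisor. If $P\pm q\,s_1(P)N\geq0$, then
$\lambda(P)>\Lambda\,s_1(P)$.
\end{proposition}

\begin{proof}
Put $d=2n+1$ and $\tau=2\Lambda C_n^{\,n}$, and choose $q$ with
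$$q^{1/d}>4(n+2)\tau\,(7C_d)^{d-1}.$$
Suppose the claim fails. Normalize $s_1(P)=1$, and then replace $P$ by a
$\bQ$-divisor lying between $P$ and $2P$. We obtain
$$1\leq s_1(P)\leq2,\qquad\lambda(P)\leq2\Lambda,\qquad P\pm qN\geq0.$$
By (\ref{width}) we have $s_n(P)\leq\tau$, and by (\ref{AI}.1) we have
$\vol(P)\geq1$.

\vskip .2cm\noindent
(a) Let $W\to X$ be a resolution. Since $H^1(W,\sO_W)=0$, every Weil divisor on
$X\times X$ is linearly equivalent to a sum of pull-backs from the factors. So
$X\times X$ is $\bQ$-factorial, and so is the total space of
$$\pi:Z=\bP(\sO(N_1)\oplus\sO(N_2))\longrightarrow X\times X.$$
Put $G=2P-qN$ and $M=\pi^*(G_1+G_2)+2q\xi$. For divisible $m$,
$$H^0(Z,mM)=\bigoplus_{|j|\leq qm}H^0(X,2mP+jN)\otimes H^0(X,2mP-jN).
\eqno(1)$$
These spaces are unchanged if we replace $X$ by $W$. As $mP+jN\geq0$, we get
from (\ref{known}.4) that $h^0(2mP+jN)\geq h^0(W,mP-A)$, with $A$ independent
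of $m$ and $j$. Hence
$$\vol(M)\geq\frac{d!}{(n!)^2}\,2q\,\vol(P)^2\geq q.$$
In particular $M$ is big. Write $s_i=s_i(M)$. By (\ref{AI}.1) we have
$s_d\geq q^{1/d}$.

On the other hand $2G+2qN=4P$ and $K_X\sim0$. So the divisors $D_x$ of
(\ref{jets}) push forward to members of $|4P|_{\bQ}$. Taking $x$ very general
and using (\ref{AI}.2), we find $s_1\leq4(n+2)\tau$. By the choice of $q$ there
is therefore an index $0<k<d$ with
$$s_{k+1}\geq7C_d\max\{s_k,\tau\}.\eqno(2)$$

Let $B\subset Z$ be the sum of the two canonical sections, so that
$K_Z+B\sim0$. Let $\Omega=\Omega_Z^{[1]}(\log B)$. By (\ref{known}.1), applied
to the corresponding bundle over $W\times W$, all subsheaves of $\Omega$ have
$c_1\leq0$. So (\ref{gap}) gives a foliation $\sF$ of rank $k$ on $Z$, with
algebraic leaves $V_z$ and conormal sheaf $\sN\subset\Omega$.

\vskip .2cm\noindent
(b) We claim that $V_z$ does not contain the fiber of $\pi$ through $z$. Choose
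$\sigma\in H^0(mM)$, non-zero, with $\ord_z\sigma>ms_{k+1}/2$. By (\ref{gap}.1)
and (2), its order along $V_z$ is greater than $6m\tau$. If $V_z$ contained the
fiber, then every component of $\sigma$ in (1) would vanish to order greater
than $6m\tau$ at $\pi(z)$.

But $2mP\pm jN\leq3mP$, so non-zero sections of $2mP\pm jN$ have order at most
$3m\tau$ at a very general point. Using bases with linearly independent initial
forms, we see that a non-zero element of the tensor product has order at most
$6m\tau$. This proves the claim.

\vskip .2cm\noindent
(c) The group $\bC^*$ acts on $Z$ along the fibers and preserves $|M|_{\bQ}$.
By the description of the leaves in (\ref{gap}.1), it preserves $\sF$. Over the
smooth locus of $X\times X$ we have $\Omega^*=\pi^*\sA$, where
$$0\longrightarrow\sO\longrightarrow\sA\longrightarrow
T_{X\times X}=T_1\oplus T_2\longrightarrow0\eqno(3)$$
is the Atiyah sequence of $N_1-N_2$. Being invariant and saturated, the
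annihilator of $\sN$ equals $\pi^*\sH$ for a saturated subsheaf
$\sH\subset\sA$. We have $c_1(\sN)=\pi^*c_1(\sH)$.

By (b) the map $\sH\to T_{X\times X}$ is injective. The saturation $\sG$ of its
image is a foliation with algebraic leaves $\pi(V_z)$, and
$$-c_1(\sH)=K_{\sG}+R$$
with $R$ an effective divisor. Write $-c_1(\sH)\sim E_1+E'_2$ with Weil
divisors $E,E'$ on $X$. By (\ref{eff}), both $E$ and $E'$ have non-negative
Iitaka dimension.

\vskip .2cm\noindent
(d) We show that $E\equiv E'\equiv0$. Let $s$ be a rational number with
$6\tau<s\leq s_{k+1}/C_d$, which exists by (2). By (\ref{gap}.2) the divisor
$2M-s\pi^*(E_1+E'_2)$ is big. Decomposing its sections as in (1), we find a
number $e$ with $|e|\leq2q$ such that
$$sE\leq4P+eN\leq6P,\qquad sE'\leq4P-eN\leq6P.$$
If $E$ or $E'$ were in $\sE$, then $\lambda(P)>\tau\geq2\Lambda$, contrary to
our assumption.

\vskip .2cm\noindent
(e) It follows that $R=0$ and $c_1(\sG)\equiv0$. So $\sH\to\sG$ is an
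isomorphism in codimension one, hence an isomorphism of reflexive sheaves.

By (\ref{known}.1), every subsheaf of $T_{X\times X}$ has $c_1\leq0$. Thus both
the kernel and the image of each projection $\sG\to T_i$ have $c_1\equiv0$.
Restricting to general fibers $X\times\{y\}$ and $\{x\}\times X$ and using
(\ref{irr}.2), we see that each of these sheaves has rank $0$ or $n$. If both
kernels vanished, we would get $T_1\simeq\sG\simeq T_2$. Then $T_X$ would be
trivial, contradicting (\ref{irr}.2). So $\sG$ contains one of the $T_i$, say
$T_1$.

Hence (3) splits over $T_1$. Restricting to $X_{\rm reg}\times\{y\}$ we obtain
a holomorphic connection on $\sO(N)|_{X_{\rm reg}}$. Therefore
$N\cdot H^{n-1}=0$ for every ample $H$. Differentiating in $H$ gives
$N^2\cdot H^{n-2}=0$. By the Hodge index theorem $N\equiv0$, a contradiction.
\end{proof}

\section{The uniform estimate}

In this section $X$ is an irreducible $K$-trivial variety of dimension $n$ and
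Picard number $\rho$. Proposition \ref{core} compares $\lambda(P)$ with
$s_1(P)$, and $s_1(P)$ tends to zero at the boundary of the big cone. So it
gives nothing when $\lambda(P)$ is small but much larger than $s_1(P)$. We get
around this by enlarging $P$ until the two numbers are comparable, without
essentially increasing $\lambda$.

\begin{lemma}\label{enlarge}
For every big class $P$ there is a class $H\geq0$ such that
$$\lambda(P+H)\leq(\rho+1)\lambda(P)\qquad\text{and}\qquad
s_1(P+H)\geq\lambda(P)/m_n.$$
\end{lemma}

\begin{proof}
Normalize $\lambda(P)=1$. Since $\lambda$ is concave and homogeneous, there is
a class $\gamma\in N_1(X)_{\bR}$ with $\gamma\cdot P=1$ and
$\gamma\cdot D\geq\lambda(D)$ for all $D\geq0$. In particular $\gamma$ is
movable, and $\gamma\geq1$ on $\sE$.

\vskip .2cm\noindent
{\bf (I)} Suppose that $\gamma\cdot Q=0$ for some non-zero class $Q\geq0$. Then
$\lambda(P+tQ)\leq1$ for all $t\geq0$. The class $Q$ is not effective, because
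$\gamma$ is positive on prime divisors. So its pull-back to a resolution is not
effective either. By (\ref{known}.4), the divisors $\lfloor tQ\rfloor+A'$ on
the resolution have sections of unbounded order at a very general point. Their
push-forwards are at most $tQ+aP$, for a fixed $a>0$. Hence $s_n(P+tQ)$ is
unbounded. By (\ref{width}), so is $s_1(P+tQ)$. We take $H=tQ$ with $t$ large.

\vskip .2cm\noindent
{\bf (II)} Suppose that $\gamma$ is positive on all non-zero pseudo-effective
classes. Then only finitely many $E\in\sE$ satisfy $\gamma\cdot E\leq2$. So the
set $\sE_0=\{E\in\sE\mid\gamma\cdot E=1\}$ is finite, and
$\gamma\geq1+\eta$ on $\sE\setminus\sE_0$ for some $\eta>0$.

Given $\epsilon>0$, write $P=\sum t_iE_i+R$ with $E_i\in\sE$, $t_i\geq0$,
$R\geq0$ and $\sum t_i>1-\epsilon$. Applying $\gamma$ gives
$$\sum t_i(\gamma\cdot E_i-1)+\gamma\cdot R<\epsilon.$$
So the sum of $R$ and of the terms with $E_i\notin\sE_0$ has $\gamma$-degree at
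most $\epsilon(1+\eta)/\eta$, and it tends to zero with $\epsilon$. Hence $P$
lies in the closed polyhedral cone generated by $\sE_0$.

By Carath\'eodory's theorem, $P$ is a positive combination of at most $\rho$
elements of $\sE_0$. Let $H$ be their sum. It is the class of a big Weil
divisor, so $s_1(H)\geq1/m_n$ by (\ref{known}.3). Finally
$\lambda(P+H)\leq\gamma\cdot(P+H)\leq1+\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{short}]
Put $\Lambda=(\rho+1)m_n$, $q=q(n,\Lambda)$ and $c=1/(\rho q)$.

Assume first that $P$ is big, and take $H$ as in (\ref{enlarge}). By continuity
there is $\theta\in[0,1]$ such that $P'=P+\theta H$ satisfies
$$s:=s_1(P')=\max\{s_1(P),\lambda(P)/m_n\}.$$
Then $\lambda(P')\leq(\rho+1)\lambda(P)\leq\Lambda s$. By (\ref{core}), one of
the classes $P'\pm qsN$ is not pseudo-effective. But $P'\pm N\geq0$, so $qs>1$.

If $s_1(P)>1/q$, then (\ref{AI}.1) gives $\vol(P)\geq q^{-n}\geq c^n$.
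Otherwise $\lambda(P)>1/q$, and there is a class $D=\sum t_iE_i\leq P$ with
$E_i\in\sE$, $t_i\geq0$ and $\sum t_i>1/q$. The representations of $D$ as a
non-negative combination of these $E_i$ form a polytope. On it $\sum t_i$ is
maximal at a vertex, and at a vertex at most $\rho$ coefficients are non-zero.
Hence $cE_i\leq P$ for some $i$.

If $P$ is not big, we apply the above to $P+\epsilon A$ with $A$ ample. The
volume tends to zero with $\epsilon$. So for small $\epsilon$ there is
$E_\epsilon\in\sE$ with $cE_\epsilon\leq P+\epsilon A$. These classes have
bounded degree, hence are finite in number, and we can pass to the limit.
\end{proof}

\section{Faces of the pseudo-effective cone}

Theorem \ref{short} provides one effective divisor in a face which has a
rational direction. To account for all rational directions, we remove the
effective part of the face as far as possible and use that $c$ is independent
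of $P$.

\begin{proposition}\label{faces}
Theorem \ref{main} holds if $X$ is an irreducible $K$-trivial variety.
\end{proposition}

\begin{proof}
If $L$ is big there is nothing to prove, so assume that it is not. After
rescaling $L$ and $N$ we may take $N$ Cartier. Let $U\subset V(L)$ be the
subspace spanned by the prime divisors in $F(L)$. Choose a basis
$D_1,\dots,D_r$ of $U$ consisting of such divisors, and put $D=\sum D_i$. We
suppose that $N\notin U$ and derive a contradiction.

For $x\geq0$ define
$$\phi(x)=\max\{\deg w\mid w\in U,\ w\leq x\}.$$
The maximum exists, since the $w\in U$ with $w\leq x$ and $\deg w\geq0$ form a
non-empty compact set. The function $\phi$ is concave and homogeneous. Moreover
$\phi(x+w)=\phi(x)+\deg w$ whenever $w\in U$ and both $x$ and $x+w$ are
pseudo-effective. The concave function $s\mapsto\phi(L+sN)$ is differentiable
at some $s_0\in(-1,1)$. Put $L'=L+s_0N$ and $\psi(s)=\phi(L'+sN)$.

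Fix $\epsilon>0$ with $\epsilon\deg D<c$, where $c$ is the constant of
(\ref{short}). The Cartier classes in $U$ form a lattice $U_0$ of full rank,
and $\{e\in U\mid\epsilon D\pm e\geq0\}$ is a neighborhood of $0$ in $U$. By
compactness of $U/U_0$, there is an integer $k$ such that among any $k+1$
points of $U$, two differ modulo $U_0$ by an element of this neighborhood.

Let $t$ be large. For $0\leq j\leq k$ the class $tL'+jN$ is pseudo-effective.
Choose $w_j\in U$ with
$$x_j:=tL'+jN-w_j\geq0,\qquad\deg w_j=\phi(tL'+jN)=t\psi(j/t).$$
There are $i\neq j$ with $w_i-w_j=w+e$, where $w\in U_0$ and
$\epsilon D\pm e\geq0$. Set
$$N'=(i-j)N-w,\qquad P=x_i+x_j+\epsilon D.$$
The class $N'$ is Cartier, and it is non-zero because $N\notin U$. Since
$N'=x_i-x_j+e$, we have
$$P+N'=2x_i+\epsilon D+e\geq0,\qquad P-N'=2x_j+\epsilon D-e\geq0.$$
The class $P$ is pseudo-effective and lies in $V(L)$. So $P\in F(L)$, and $P$
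is not big. By (\ref{short}) there is $E\in\sE$ with $cE\leq P$. The components
of an effective multiple of $E$ then lie in $F(L)$. Hence $E\in U$, and
$$\phi(P)\geq c\deg E\geq c.$$
On the other hand
$$\phi(P)=2t\,\psi\Big(\frac{i+j}{2t}\Big)-t\,\psi\Big(\frac it\Big)
-t\,\psi\Big(\frac jt\Big)+\epsilon\deg D.$$
Here $i,j\leq k$, and $\psi$ is differentiable at $0$. So the right hand side
tends to $\epsilon\deg D<c$ as $t\to\infty$. This is the desired contradiction.
\end{proof}

\begin{lemma}\label{abelian}
Theorem \ref{main} holds if $X$ is an abelian variety.
\end{lemma}

\begin{proof}
View classes as hermitian forms; the pseudo-effective ones are the
semi-positive ones. From $L\pm N\geq0$ we get $\ker L\subset\ker N$. Since $N$
is rational, $\ker N$ is the tangent space of an abelian subvariety $B$, and
$N$ is the pull-back of a rational class on $X/B$. So $N$ is a rational
combination of pull-backs of prime divisors on $X/B$. The kernel of each of
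these contains $\ker L$, so each of them lies in $F(L)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
As recalled in \S1, there is a generically finite surjective morphism
$$g:\tilde X=X_0\times X_1\times\dots\times X_r\longrightarrow X,$$
with $X_0$ abelian and $X_1,\dots,X_r$ irreducible $K$-trivial. At most one
factor is irregular, so $N^1(\tilde X)=\bigoplus N^1(X_i)$. A class is
pseudo-effective if and only if all its components are. We apply (\ref{faces})
and (\ref{abelian}) to the components of $g^*L$ and $g^*N$. This writes $g^*N$
as a rational combination of $\bQ$-Cartier prime divisors $\tilde D_i$ with
$g^*L-\epsilon\tilde D_i$ pseudo-effective. Now push forward by $g$.
\end{proof}

\section{Applications and examples}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) If $L$ is not totally irrational, then by (\ref{main}) the face $F(L)$
contains a prime divisor $E$. Let $t$ be maximal with $tE\leq L$. Then
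$F(L-tE)$ is a face of $F(L)$ not containing $E$, so it has smaller dimension.
We conclude by induction.

\vskip .2cm\noindent
(2) Choose prime divisors $D_1,\dots,D_r$ in $F(L)$ spanning the same space as
all prime divisors in $F(L)$, and put $D=\sum D_i$. Then a prime divisor lies
in $F(L)$ if and only if it lies in $F(D)$. For small rational $\epsilon>0$ let
$X\dashrightarrow X'$ be a good minimal model of $(X,\epsilon D)$. The
transform of $D$ is $\bQ$-linearly equivalent to $f^*H$, where $f:X'\to Y$ is a
fibration and $H$ is ample. By (\ref{main}) it suffices to show that the prime
divisors in $F(D)$ are the contracted and the vertical ones.

The contracted divisors are components of $D$. A vertical divisor is a
component of a member of $|f^*H|_{\bQ}$, hence of a member of $|D|_{\bQ}$. So
both kinds lie in $F(D)$.

For the converse we may assume $\dim Y<\dim X$. Let $C$ be a general complete
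intersection curve in a general fiber of $f$. It lies in the locus where
$X'\dashrightarrow X$ is an isomorphism. On $X$ these curves form a covering
family with $D\cdot C=0$. So every class in $V(D)$ vanishes on $C$. In
particular no horizontal divisor lies in $F(D)$.

\vskip .2cm\noindent
(3) Since $L$ is rational, (\ref{main}) with $N=L$ shows $L\in V(D)$. If
$\dim Y<\dim X$, then $L\cdot C=0$ for the curves just constructed, which is
excluded. So $D$ is big, and so is $L$. If $L$ is strictly nef, it is therefore
semi-ample by the base point free theorem, hence ample.
\end{proof}

For real classes we obtain the following criterion, in which the top
self-intersection does not appear.

\begin{corollary}
Let $X$ be as in (\ref{main}), of dimension $n$. Let $L$ be a nef $\bR$-divisor
with $L^{n-1}\cdot D>0$ for every prime divisor $D$. Then $L$ is big or totally
irrational.
\end{corollary}

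\begin{proof}
If $L$ is not totally irrational, then $\epsilon D\leq L$ for some prime
divisor $D$ and some $\epsilon>0$. Hence
$L^n\geq\epsilon L^{n-1}\cdot D>0$.
\end{proof}

Inside the cone, Theorem \ref{short} bounds the geometry of a class from below
in terms of convex geometry alone.

\begin{corollary}
Let $X$ be an irreducible $K$-trivial variety and $P$ a big class. Let $v(P)$
be the Lebesgue measure of $\{D\mid-P\leq D\leq P\}$, normalized by the lattice
of Cartier classes. Then
$$\max\{\vol(P)^{1/n},\lambda(P)\}\geq\frac{c(n,\rho)}2\,v(P)^{1/\rho}.$$
\end{corollary}

\begin{proof}
Rescale so that $v(P)=2^\rho$. Minkowski's theorem gives a Cartier class
$N\not\equiv0$ with $P\pm N\geq0$, and (\ref{short}) applies.
\end{proof}

\begin{remark}
The statements are sharp in the following respects.
\begin{enumerate}
\item In (\ref{main}) the class $N$ must be rational. Take $L=N$ on an
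irrational boundary ray of the nef cone of an abelian surface. Such a ray
contains no effective divisor.
\item The condition on $K_X$ cannot be dropped. In Mumford's example
[Ha70, I.10], the strictly nef bundle $L=N=\sO(1)$ spans a face without
effective divisors.
\item The first alternative in (\ref{short}) is needed if $c$ is to depend only
on $n$ and $\rho$. Take a K3 surface whose Picard lattice has an orthogonal
basis $H,N$ with $H$ nef, $H^2=2e$ and $N^2=-4$. Put $P=\sqrt{2/e}\,H$. Then
$P^2=4$ and $(P\pm N)^2=0$, so $P\pm N\geq0$. There is no $(-2)$-class
orthogonal to $H$, so every $E\in\sE$ has $P\cdot E\geq\sqrt{8e}$. Thus
$\lambda(P)\to0$ as $e\to\infty$.
\end{enumerate}
\end{remark}

\end{document}
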